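\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\leq{\leqslant}
\def\geq{\geqslant}
\def\la{\lambda}
\def\si{\sigma}
\def\ga{\gamma}
\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\F{\mathbb F}
\def\id{\mathrm{id}}
\def\diag{\operatorname{diag}}
\def\tr{\mathsf T}

\begin{document}
\title[Stretch factors on nonorientable surfaces]{Pseudo-Anosov stretch factors on nonorientable surfaces of every large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a real number $\la>1$ is the stretch factor of a pseudo-Anosov map of a
nonorientable surface exactly when it is an algebraic unit whose other conjugates lie in the
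annulus $1/\la<|z|<\la$. Such a number occurs, with no passage to a power, on the closed
nonorientable surface of every sufficiently large genus. The maps come from graphs with a cyclic
symmetry, by gluing parallelograms. A convexity argument in $\Q(\la)$ supplies a graph suited to a
given $\la$. The genus is then adjusted by a local change of the gluing and by branched covers.

The same tools determine the stretch factors of orientation-reversing pseudo-Anosov maps of
orientable surfaces.
\end{abstract}

\maketitle

\section{\bf{Introduction}}

A homeomorphism of a surface is {\it pseudo-Anosov} if it preserves a pair of transverse singular
measured foliations, multiplying one measure by a number $\la>1$ and the other by $1/\la$. The
number $\la$ is its {\it stretch factor}. Our surfaces are connected and closed, possibly with
finitely many marked points. We write $\mathcal N_g$ for the connected sum of $g$ projective
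planes, and $A(\la)$ for the open annulus $1/\la<|z|<\la$. The purpose of this paper is to prove
the next theorem.

\begin{theorem}\label{ThN} For a real number $\la>1$ the following are equivalent.
\begin{enumerate}
\item[(a)] $\la$ is the stretch factor of a pseudo-Anosov map of some nonorientable surface.
\item[(b)] $\la$ is an algebraic unit, and all its conjugates other than $\la$ itself lie in $A(\la)$.
\item[(c)] For every sufficiently large $g$, there is a pseudo-Anosov map of $\mathcal N_g$ with
stretch factor $\la$ and with an orientable invariant foliation.
\end{enumerate}
\end{theorem}

Note that (b) does not allow $1/\la$ or $-1/\la$ to be a conjugate. The necessity of (b) is
essentially in the work of Strenner \cite{St1} and of Liechti and Strenner \cite{LS}, and what is
new is that (b) implies (c). It was known that stretch factors on nonorientable surfaces can have
any degree from $3$ upwards \cite{St1}, and several explicit families had been found \cite{LS}.
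As far as we know, there was no converse to the necessary condition, even with $\la$ replaced by
a power.

We recall some of the history. Thurston \cite{Th} introduced pseudo-Anosov maps and showed that
their stretch factors are algebraic integers. Fried \cite{Fr} proved that they are units whose
conjugates lie in the closure of $A(\la)$, and asked whether every such unit has a power that is
a stretch factor. On orientable surfaces, Pankau \cite{Pa} realized a power of every Salem
number. Liechti and Pankau \cite{LP} extended this to the bi-Perron units whose conjugates are
all real or of modulus $1$. On surfaces of infinite type, Hillen, Loving and Wu \cite{HLW} have
shown that every weak Perron number is the stretch factor of an end-periodic map. See Rafiqi and
Zeytin \cite{RZ} for a recent survey, and \cite{FLP} for the general theory.

The arithmetic of the nonorientable case is different. There a stretch factor is never conjugate
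to its inverse, and has no conjugate on the unit circle \cite{St1,LS}. Thus no quadratic unit and
no Salem number occurs. There is also a restriction in each fixed genus: if a map of
$\mathcal N_g$ has an orientable invariant foliation, then $\la$ is a zero of a monic integer
polynomial of degree $g-1$ that is reciprocal modulo $2$ \cite{St2,LS}. By Theorem \ref{ThN},
this restriction excludes no number once $g$ is allowed to grow.

A map of a nonorientable surface lifts to an orientation-reversing map of the orientation double
cover. Orientation-reversing pseudo-Anosov maps have mainly been studied for their smallest
stretch factors \cite{LS,DLLP}. We can describe the whole set.

\begin{theorem}\label{ThR} A real number $\la>1$ is the stretch factor of an
orientation-reversing pseudo-Anosov map of an orientable surface if and only if it is an
algebraic unit whose conjugates, other than $\la$ and possibly $-1/\la$, lie in $A(\la)$. In that
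case there is such a map, with orientable invariant foliations, in every sufficiently large genus.
\end{theorem}

For instance, the golden ratio is allowed by Theorem \ref{ThR} but not by Theorem \ref{ThN}.

We close this section with a large supply of numbers satisfying (b).

\begin{corollary}\label{CorP} Every Pisot unit of degree at least $3$ is a stretch factor on
$\mathcal N_g$ for all sufficiently large $g$. The fields generated by stretch factors on
nonorientable surfaces are exactly the real number fields of degree at least $3$.
\end{corollary}

Indeed, a Pisot unit $\la$ of degree at least $3$ has two or more other conjugates. Their moduli
are less than $1$ and have product $1/\la$, so each exceeds $1/\la$. Every real number field
other than $\Q$ is generated by a Pisot unit, while no number of degree $1$ or $2$ satisfies (b).

\section{\bf{Outline of the proof}}

In Section \ref{S-con} we construct a pseudo-Anosov map with stretch factor $\la$ from a relation
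\begin{equation}\label{E-main}
(\la^N-1)\,y=\sum_{s=1}^{N-1}\la^sX_s\,y,\qquad X_{N-s}=X_s^{\tr},
\end{equation}
in which the $X_s$ are nonnegative integer matrices and $y$ is a positive vector. This is a flat
version of Penner's construction \cite{Pe1}, combined with a rotation as in \cite{Pe2}. Liechti
and Strenner \cite{LS} used that combination on nonorientable surfaces, for certain $1\times1$
matrices with entries $0$ and $1$. When $N$ is odd we can also choose the parity of the genus.

We then have to solve (\ref{E-main}) for a given $\la$. Section \ref{S-pos} makes the matrices
nonnegative, by an argument with cones and lattices of the kind introduced by Lind \cite{Li}; see
also Handelman \cite{Ha}. Section \ref{S-mat} makes them integral, with $N$ odd. Finally, in
Section \ref{S-cov} we take covers branched along periodic orbits. These lead from one example
of odd genus to examples of every large genus.

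\section{\bf{Construction of pseudo-Anosov maps from graphs}}\label{S-con}

By a {\it model} for $\la$ we mean a pair $(S,\phi)$ of the following kind. The closed connected
surface $S$ has a flat metric with finitely many cone points. Away from them it has an atlas with
transition maps $(\xi,\eta)\mapsto(\pm\xi+a,\eta+b)$. The homeomorphism $\phi$ of $S$ has
derivative $\diag(\pm\la^{-1},\la)$ in these charts. As the upward direction is well defined, all
cone angles are multiples of $2\pi$, and we treat points of angle $2\pi$ as ordinary points. The
horizontal and vertical foliations show that $\phi$ is pseudo-Anosov with stretch factor $\la$
(or Anosov, if there is no cone point). The vertical foliation is orientable.

Let $\Gamma$ be a finite connected graph with at least one edge. We allow multiple edges but no
loops. Choose a cyclic order of the half-edges at each vertex. For a half-edge $p$, let $\bar p$
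be the other half of its edge, and let $\pi p$ be the next half-edge at its vertex. For each edge
$\{p,\bar p\}$ take a quadrilateral whose corners, in order, are
$$
B_p,\quad C_p,\quad T_p,\quad C_{\bar p},\qquad\text{where }B_{\bar p}=B_p\text{ and }T_{\bar p}=T_p.
$$
Call $B_pC_{\bar p}$ the {\it entry side} of $p$, and the opposite side $C_pT_p$ the {\it exit
side} of $p$. Glue the exit side of each $p$ to the entry side of $\pi p$, so that
\begin{equation}\label{E-glue}
C_p\sim B_{\pi p},\qquad T_p\sim C_{\overline{\pi p}}.
\end{equation}
Every side is used once, and we obtain a closed connected surface.

Now attach to each vertex $u$ of $\Gamma$ a vector $v_u=(\xi_u,\eta_u)$ with positive
coordinates. If $p$ is at $u$ and $\bar p$ is at $w$, give their quadrilateral the shape of the
parallelogram
\begin{equation}\label{E-par}
B_p=(0,0),\quad C_p=(-\xi_w,\eta_w),\quad C_{\bar p}=(\xi_u,\eta_u),\quad T_p=C_p+C_{\bar p}.
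\end{equation}
We call this the {\it picture} for $p$. The picture for $\bar p$ is its mirror image in the
vertical axis. In the pictures for $p$ and $\pi p$, the gluing (\ref{E-glue}) is a translation.
So we have a flat surface $S(v)$ with an atlas of the required kind.

Lay the pictures for $\dots,p,\pi p,\pi^2p,\dots$ side by side in the plane. Their sides $B_pC_p$
form a broken line $P_u$, which is invariant under translation by
$$
\ell_u=\sum_w(-\xi_w,\eta_w).
$$
The sum is over the neighbours $w$ of $u$, counted with multiplicity. The parallelograms fill the
strip between $P_u$ and $P_u+v_u$. The quotient of this strip by $\ell_u$ is an annulus $Z_u$.

\begin{lemma}\label{L-recut}
\begin{enumerate}
\item[(a)] $S(v)$ is orientable if and only if $\Gamma$ is bipartite.
\item[(b)] Let $v'$ be obtained from $v$ by replacing $v_u$ by $v_u+\ell_u$, for all $u$ in a
set of pairwise nonadjacent vertices. If these new vectors have positive coordinates, then there
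is an isometry $S(v')\to S(v)$ that preserves the upward direction. It is the identity on the
parallelograms of the edges that avoid these vertices, and on the annuli $Z_u$ at these vertices.
\end{enumerate}
\end{lemma}

\begin{proof} (a) The pictures orient each $Z_u$. Each parallelogram lies in two of these annuli,
which orient it oppositely, and each gluing takes place within an annulus. So an orientation of
$S(v)$ amounts to a choice of sign at each vertex of $\Gamma$, with opposite signs at the two
ends of every edge.

(b) The line $P_u$ is unchanged, because the neighbours of $u$ keep their vectors. It is the graph
of a decreasing function, so translating it by a vector with positive coordinates sweeps out
exactly the strip between it and its translate. Since $P_u+v_u+\ell_u=P_u+v_u$, the old and new
strips coincide. Each side on $P_u$ stays where it was. Each side on the other boundary moves by
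$\ell_u$, and so is unchanged in the quotient. Thus $Z_u$ is the same flat annulus as before, with
the same labelled sides on its boundary. The other parallelograms, and the remaining gluings, are
not affected.
\end{proof}

Next let $N\geq3$, and let $X_1,\dots,X_{N-1}$ be nonnegative integer $n\times n$ matrices with
$X_{N-s}=X_s^{\tr}$. If $N$ is even we require that $X_{N/2}=0$. Their {\it graph} $\Gamma$ has
vertices $(a,i)$, for $a\in\Z/N\Z$ and $1\leq i\leq n$. For $1\leq s<N/2$ it has $(X_s)_{ik}$
numbered edges joining $(a,i)$ to $(a+s,k)$. The same count of edges is then valid for all $s$.
The rotation $\rho:(a,i)\mapsto(a+1,i)$ generates a group of order $N$, which acts freely on the
vertices and on the edges. We choose the cyclic orders arbitrarily at the vertices $(0,i)$, and
carry them to the other vertices by $\rho$.

\begin{proposition}\label{P-model} Suppose that $\Gamma$ is connected, and that (\ref{E-main})
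holds for some $\la>1$ and some positive vector $y$. Then the surface built from $\Gamma$ carries
a model $(S,\phi)$ for $\la$. If $N$ is even and $X_s=0$ for all even $s$, then $S$ is orientable
and $\phi$ reverses its orientation.
\end{proposition}

\begin{proof} Put $X=\sum_s\la^sX_s$. This matrix is irreducible, as $\Gamma$ is connected. It
has the positive eigenvector $y$, so its Perron--Frobenius eigenvalue is $\la^N-1$. Hence there
is a positive vector $x$ with $X^{\tr}x=(\la^N-1)x$. Define
$$
v_{(a,i)}=(\la^{-a}x_i,\ \la^ay_i)\qquad(0\leq a<N).
$$
Since $\sum_s\la^{-s}X_s=\la^{-N}X^{\tr}$, we have
$$
\ell_{(0,i)}=\big(-\la^{-N}(X^{\tr}x)_i,\ (Xy)_i\big)=\big((\la^{-N}-1)x_i,\ (\la^N-1)y_i\big).
$$
Therefore $v_{(0,i)}+\ell_{(0,i)}=(\la^{-N}x_i,\la^Ny_i)$. This vector has positive coordinates,
and the vertices $(0,i)$ are pairwise nonadjacent. So Lemma \ref{L-recut}(b) applies to them.

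The new vectors satisfy $v'_{\rho u}=\diag(\la^{-1},\la)\,v_u$ for every vertex $u$. Thus
$\diag(\la^{-1},\la)$ takes the picture for $p$ in $S(v)$ to the picture for $\rho p$ in $S(v')$.
As $\rho$ respects the cyclic orders, these maps fit together to give a homeomorphism
$S(v)\to S(v')$. Following it by the isometry $S(v')\to S(v)$ gives $\phi$.

Under the last hypothesis, the sign $(-1)^a$ at $(a,i)$ defines an orientation of both surfaces.
The isometry preserves this orientation, and the map induced by $\rho$ reverses it.
\end{proof}

The cyclic orders have no effect on $\la$, but they do affect the surface.

\begin{lemma}\label{L-parity} Suppose that $N$ is odd and that $\sum_{s<N/2}(X_s)_{11}\geq3$.
Then the cyclic orders can be chosen so that the Euler characteristic $\chi(S)$ is odd.
\end{lemma}

\begin{proof} We have $\chi(S)=V-E$, where $E$ is the number of edges of $\Gamma$ and $V$ is the
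number of classes of corners under (\ref{E-glue}). The rotation permutes these classes, in orbits
of odd size. So $V$ has the same parity as the number $V_0$ of orbits. This $V_0$ is the number of
classes of corners obtained by applying the rule (\ref{E-glue}) to the quotient graph
$\Gamma/\rho$. It is enough to find two choices of cyclic orders whose values of $V_0$ differ
by $1$.

By hypothesis $\Gamma/\rho$ has three loops $\{p,\bar p\}$, $\{q,\bar q\}$, $\{r,\bar r\}$ at one
vertex. Make their six half-edges consecutive. In the order $p,\bar p,q,\bar q,r,\bar r$, the five
gluings between consecutive ones divide the twelve corners into the classes
$$
\{B_p,C_p,T_p,C_{\bar q},B_r,C_r,T_r\},\qquad \{C_{\bar p},B_q,C_q,T_q,C_{\bar r}\}.
$$
In the order $p,q,\bar p,r,\bar q,\bar r$ the classes are
$$
\{B_p,C_q,T_r\},\qquad\{C_{\bar p},B_r,C_{\bar q},T_p,C_{\bar r}\},\qquad\{C_p,B_q,C_r,T_q\}.
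$$
In both cases the only sides still unglued are the entry side $B_pC_{\bar p}$ of $p$ and the exit
side $C_{\bar r}T_r$ of $\bar r$. In both cases the only identifications among their ends are
$B_p\sim T_r$ and $C_{\bar p}\sim C_{\bar r}$. So, if everything else is kept the same, the second
order gives exactly one more class than the first.
\end{proof}

\section{\bf{Positive combinations in a number field}}\label{S-pos}

Let $F\subset\R$ be a number field. The letter $\si$ will denote an embedding of $F$ in $\C$. Call
a sequence $\tau_0,\tau_1,\dots$ in $F$ {\it separating} if, for every $\si$,
$$
\si(\tau_j)=(\kappa_\si+o(1))\,\mu_\si^j\qquad(j\to\infty),
$$
where the $\kappa_\si$ are nonzero, the $\mu_\si$ are nonzero and distinct, and $\mu_\si>0$ only
when $\si$ is real and $\kappa_\si>0$.

We shall use a familiar averaging argument. Suppose that $b_j=\sum_\omega a_\omega\omega^j+o(1)$,
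the sum being over finitely many distinct numbers $\omega$ of modulus $1$. Then $a_\omega$ is the
mean value of $b_j\omega^{-j}$. Hence
\begin{equation}\label{E-av}
b_j\geq0\ \text{ for all }j\quad\Longrightarrow\quad|a_\omega|\leq a_1\ \text{ for all }\omega,
\end{equation}
with $a_1=0$ if $\omega=1$ does not occur.

\begin{lemma}\label{L-span} A separating sequence spans $F$ over $\Q$.
\end{lemma}

\begin{proof} Otherwise some nonzero linear form $\sum_\si c_\si\si$ vanishes on every $\tau_j$.
Let $r$ be the largest $|\mu_\si|$ with $c_\si\ne0$. Dividing by $r^j$ and averaging gives
$c_\si\kappa_\si=0$ whenever $|\mu_\si|=r$, a contradiction.
\end{proof}

Write $E_{ik}$ for the $n\times n$ matrix with $1$ in position $(i,k)$ and $0$ elsewhere.

\begin{proposition}\label{P-cone} Let $(\tau_j)$ be separating. Let $y\in F^n$ be a positive
vector such that $\si(y)$ has entries of both signs for every real $\si\ne\id$. Let $\mathcal G$
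be a family of vectors in $F^n$ that generates a finitely generated group $\Lambda$. Assume that
each of the vectors
\begin{equation}\label{E-gens}
\tau_jE_{ii}\,y,\qquad \tau_j(E_{ik}+E_{ki})\,y
\end{equation}
is a sum of members of $\mathcal G$. Finally, let $(\theta_M)$ be a sequence in $F$ with
$$
\theta_M\,y\in\Lambda,\qquad\theta_M\to+\infty,\qquad\si(\theta_M)=o(\theta_M)\quad(\si\ne\id).
$$
Then, for every sufficiently large finite subfamily $g_1,\dots,g_m$ of $\mathcal G$, and all large
$M$, the vector $\theta_My$ is a combination of $g_1,\dots,g_m$ with positive integer coefficients.
\end{proposition}

\begin{proof} We work in the real vector space $(F\otimes\R)^n$, to which each $\si$ extends. Let
$y^*$ be the point with $\id(y^*)=y$ and $\si(y^*)=0$ for $\si\ne\id$. We first show that $y^*$ is
interior to the convex cone generated by $\mathcal G$.

If it is not, there is a nonzero real linear form
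$$
L(w)=\sum_\si\sum_{i=1}^nc_{\si i}\,\si(w_i)
$$
that is nonnegative on $\mathcal G$ and has $L(y^*)\leq0$. Let $r$ be the largest $|\mu_\si|$ for
which some $c_{\si i}$ is nonzero. For each $i$,
$$
0\leq r^{-j}L(\tau_jE_{ii}y)=\sum_{|\mu_\si|=r}c_{\si i}\,\si(y_i)\,\kappa_\si\,(\mu_\si/r)^j+o(1).
$$
By (\ref{E-av}) there is an embedding $\si$ with $\mu_\si=r$. It is real, and the numbers
$c_{\si i}\si(y_i)$ are nonnegative and not all zero. If $\si=\id$, then their sum is $L(y^*)$,
contrary to $L(y^*)\leq0$. If $\si\ne\id$, choose $i$ with $c_{\si i}\si(y_i)>0$, and $k$ with
$\si(y_k)\si(y_i)<0$. Then $c_{\si i}\si(y_k)<0$ and $c_{\si k}\si(y_i)\leq0$. So the nonnegative
sequence $r^{-j}L\big(\tau_j(E_{ik}+E_{ki})y\big)$ has mean value
$$
\kappa_\si\big(c_{\si i}\si(y_k)+c_{\si k}\si(y_i)\big)<0,
$$
which is again impossible.

Thus $y^*$ is interior to a simplex lying in the cone. Consequently every large enough finite
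subfamily $g_1,\dots,g_m$ generates $\Lambda$ and has $y^*$ in the interior of its own cone. The
group $\Lambda$ is discrete, being a finitely generated subgroup of $F^n$. So it has only finitely
many points of the form $\sum t_\nu g_\nu$ with all $0\leq t_\nu<1$. Express each of them as an
integer combination of the $g_\nu$, and take an integer $H$ exceeding the moduli of all the
coefficients used.

The vector $\theta_My$ tends to infinity, and its direction tends to that of $y^*$. Hence, for
large $M$,
$$
\theta_My-H\sum_\nu g_\nu=\sum_\nu r_\nu g_\nu
$$
with real $r_\nu\geq0$. Then $\theta_My-\sum_\nu(H+\lfloor r_\nu\rfloor)g_\nu$ is one of our
finitely many points. Substituting its expression gives the result.
\end{proof}

\section{\bf{The matrices for a given unit}}\label{S-mat}

We now apply Proposition \ref{P-cone} to the numbers of Theorem \ref{ThN}. The vector $y$ has to
serve two purposes. Its conjugates must change sign, and $\Lambda$ must contain the left-hand side
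of (\ref{E-main}), suitably scaled, for odd $N$.

\begin{lemma}\label{L-mat} Let $\la$ satisfy condition (b) of Theorem \ref{ThN}. Then there is a
model $(S,\phi)$ for $\la$ with $S$ nonorientable and $\chi(S)$ odd.
\end{lemma}

\begin{proof} Put $F=\Q(\la)$ and $R=\Z[\la]$, so that $\la^{-1}\in R$. As $1/\la$ is not a
conjugate of $\la$, the inverse of a conjugate is never a conjugate. In particular no conjugate
has modulus $1$. It follows that
$$
\tau_j=\la^{j+1}+\la^{-j}\qquad(j\geq0)
$$
is separating: we have $\mu_\si=\kappa_\si=\si(\la)$ if $|\si(\la)|>1$, and $\mu_\si=1/\si(\la)$,
$\kappa_\si=1$ otherwise. By Lemma \ref{L-span} there is a positive integer $D$ with
$DR\subset\sum_j\Z\tau_j$.

Choose $\ga\in DR$ with $\ga>0$ and with $\si(\ga)<0$ for every real $\si\ne\id$. This is possible
because $DR$ is a lattice in $F\otimes\R$. Take $n=D+1$ and
$$
y=(1,\dots,1,\ga)^{\tr}.
$$
Let $\mathcal G$ consist of the vectors
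$$
g(j,i,k)=(\la^{j+1}E_{ik}+\la^{-j}E_{ki})\,y\qquad(j\geq0,\ 1\leq i,k\leq n).
$$
They generate a subgroup $\Lambda$ of $R^n$, and the vectors (\ref{E-gens}) are sums of them.

We claim that $Ry\subset\Lambda$. Let $e_1,\dots,e_n$ be the standard basis. Since
$g(j,1,1)=\tau_je_1$, we have $DRe_1\subset\Lambda$. Further,
$$
\sum_{i=1}^Dg(j,i,1)=\la^{j+1}(e_1+\dots+e_D)+D\la^{-j}e_1,\qquad
g(j,n,1)=\la^{j+1}e_n+\ga\la^{-j}e_1.
$$
In each equation the last term lies in $DRe_1$. The powers $\la^{j+1}$ generate the additive group
of $R$, because $\la$ is a unit. So $\Lambda$ contains both $R(e_1+\dots+e_D)$ and $Re_n$, and the
claim follows.

Put $\theta_M=\la^{M+1}-\la^{-M}$. For $\si\ne\id$ we have $\si(\la)\in A(\la)$, and so
$\si(\theta_M)=o(\theta_M)$. Proposition \ref{P-cone} now gives integers $M>J\geq2$, and matrices
$Y_0,\dots,Y_J$ with positive integer entries, such that
$$
(\la^{M+1}-\la^{-M})\,y=\sum_{j=0}^J(\la^{j+1}Y_j+\la^{-j}Y_j^{\tr})\,y.
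$$
Multiplication by $\la^M$ turns this into (\ref{E-main}), with $N=2M+1$,
$$
X_{M+1+j}=Y_j,\qquad X_{M-j}=Y_j^{\tr}\qquad(0\leq j\leq J),
$$
and all other $X_s$ zero.

The matrix $X_M$ is positive, and $M$ is prime to $N$. So the vertices $(a,1)$ of the graph lie on
a cycle of odd length $N$, and every other vertex is adjacent to this cycle. Thus the graph is
connected and not bipartite. Also $\sum_{s<N/2}(X_s)_{11}\geq J+1\geq3$. Proposition
\ref{P-model} and Lemmas \ref{L-recut}(a) and \ref{L-parity} give the required model.
\end{proof}

\begin{remark} We cannot in general take $n=1$. A polynomial $t^N-\sum a_st^s-1$ with all
$a_s\geq0$ has only one positive zero, whereas $\la$ may have other positive conjugates.
\end{remark}

\section{\bf{Covers branched along periodic orbits}}\label{S-cov}

Let $(S,\phi)$ be a model for $\la$. If $\phi$ lifts to a connected branched cover of $S$, then
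pulling back the flat structure makes the lift a model for the same $\la$. It matters here that
$\phi$ itself lifts, and not merely a power of it.

\begin{lemma}\label{L-cover} For every sufficiently large $k$,
\begin{enumerate}
\item[(a)] $\phi$ lifts to a connected double cover of $S$ with exactly $2k$ branch points;
\item[(b)] if $S$ is nonorientable, $\phi$ lifts to a connected cyclic triple cover of $S$ with
exactly $k$ branch points.
\end{enumerate}
These covers are nonorientable if $S$ is.
\end{lemma}

\begin{proof} Let $p$ be $2$ or $3$, and let $W$ be the mapping torus of $\phi$. A periodic orbit
of $\phi$ that avoids the cone points gives a closed curve in $W$. Call the orbit {\it good} if
$p=2$, or if $p=3$ and the normal bundle of this curve is orientable. In the second case we fix an
orientation of the bundle. A good orbit has a Thom class with coefficients in $\F_p$, and hence a
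class in the finite group $H^2(W;\F_p)$.

Let $\mathcal L\subset W$ be a nonempty union of good orbits, and suppose that some combination of
their classes, with all coefficients nonzero, vanishes. The exact sequence
$$
H^1(W\setminus\mathcal L;\F_p)\longrightarrow H^2(W,W\setminus\mathcal L;\F_p)
\longrightarrow H^2(W;\F_p)
$$
then gives a class in the first group that is nonzero on every meridian of $\mathcal L$. Its
restriction to the punctured fibre $S\setminus\mathcal L$ is invariant under $\phi$. It therefore
defines a connected cyclic cover of $S$ of degree $p$, branched exactly over $S\cap\mathcal L$, to
which $\phi$ lifts. A cover of prime degree with a branch point cannot factor through an
unbranched double cover. So this cover is nonorientable if $S$ is.

It remains to find $\mathcal L$. By the theory of Markov partitions \cite{FLP}, the number of fixed
points of $\phi^k$ lies between two positive multiples of $\la^k$ for large $k$. Only
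$O(\la^{k/2})$ of them have period less than $k$. Hence the number of orbits of exact period $k$
tends to infinity. If $S$ is nonorientable, apply the same count to the orientation-preserving
lift $\widehat\phi$ of $\phi$ to the orientation double cover. A fixed point of $\widehat\phi^{\,k}$
lies over a fixed point of $\phi^k$ at which $\phi^k$ preserves the local orientation. So in both
parts of the lemma the number of good orbits of exact period $k$ tends to infinity.

For every large $k$ there are therefore three good orbits of period $k$ with the same class. Two
of them, with coefficients $1$ and $-1$, give $2k$ branch points. This proves (a), and proves (b)
for an even number of branch points. When $p=3$, the three classes sum to zero. Fix such a triple,
of odd period $k_0$, and add a pair of period $k>k_0$. This gives $3k_0+2k$ branch points, and
completes the proof of (b).
\end{proof}

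\section{\bf{Proof of Theorem \ref{ThN}}}

We need one standard fact \cite{Fr}, \cite[Theorem 5.3]{McM}. Suppose that an orientation-preserving
pseudo-Anosov (or Anosov) map of a closed orientable surface has orientable foliations and stretch
factor $\la$. Then, up to a common sign, $\la$ and $1/\la$ are simple eigenvalues of its action on
first cohomology, and all the other eigenvalues lie in $A(\la)$. The next lemma is deduced from
this as in \cite{St1,LS}.

\begin{lemma}\label{L-nec} The stretch factor $\la$ of a pseudo-Anosov map $\phi$ of a surface $S$
is an algebraic unit. If $S$ is orientable and $\phi$ reverses the orientation, then every
conjugate of $\la$ lies in $\{\la,-1/\la\}\cup A(\la)$. If $S$ is nonorientable, then every
conjugate lies in $\{\la\}\cup A(\la)$.
\end{lemma}

\begin{proof} The two foliations give $S$ a flat structure whose linear holonomy consists of
matrices $\diag(\pm1,\pm1)$. Let $\widetilde S$ be the connected regular branched cover defined by
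this holonomy. It is closed and orientable, and both foliations lift to orientable ones. As $\phi$
preserves the holonomy, it lifts to a map $\psi$ of $\widetilde S$, with a constant derivative
$\diag(\eps_1\la,\eps_2/\la)$ where $\eps_1,\eps_2=\pm1$.

The two coordinate $1$-forms give eigenvectors of $\psi^*$ in $H^1(\widetilde S;\R)$, with
eigenvalues $\eps_1\la$ and $\eps_2/\la$. Apply the fact above to $\psi^2$. It shows that the
eigenvalues of $\eps_1\psi^*$ are $\la$, $\eps_1\eps_2/\la$, and numbers in $A(\la)$. Since
$\eps_1\psi^*$ is an automorphism of $H^1(\widetilde S;\Z)$, the number $\la$ is a unit and its
conjugates are among these eigenvalues.

If $\phi$ reverses an orientation of $S$, then $\eps_1\eps_2=-1$. If $S$ is nonorientable, then
some deck transformation reverses the orientation of $\widetilde S$. Composing $\psi$ with it
changes the sign of $\eps_1\eps_2$. Both signs thus occur, and neither $1/\la$ nor $-1/\la$ can be
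a conjugate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThN}] Clearly (c) implies (a), and Lemma \ref{L-nec} shows
that (a) implies (b). Assume (b), and take the model $(S,\phi)$ of Lemma \ref{L-mat}. By Lemma
\ref{L-cover} and the Riemann--Hurwitz formula, for all large $k$ there are models for $\la$ on
nonorientable surfaces of Euler characteristic
$$
2\chi(S)-2k\qquad\text{and}\qquad3\chi(S)-2k.
$$
As $\chi(S)$ is odd, these values include $\chi(\mathcal N_g)=2-g$ for all large $g$. This
proves (c).
\end{proof}

\section{\bf{Proof of Theorem \ref{ThR}}}

\begin{proof} The condition is necessary by Lemma \ref{L-nec}. For the converse it is enough to
find one orientation-reversing model $(S,\phi)$ for $\la$. The covers of Lemma \ref{L-cover}(a)
then have Euler characteristic $2\chi(S)-2k$, and so give every large genus. On an orientable
surface both foliations of a model are orientable.

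If $-1/\la$ is not a conjugate of $\la$, take the model of Lemma \ref{L-mat} and use its
orientation-reversing lift to the orientation double cover.

Suppose then that $-1/\la$ is a conjugate. Put $u=\la-1/\la$ and $F=\Q(u)$. The numbers
$$
U_k=\frac{\la^k-(-\la)^{-k}}{\la+\la^{-1}}
$$
satisfy $U_0=0$, $U_1=1$ and $U_{k+1}=uU_k+U_{k-1}$, so they lie in $\Z[u]$. Each embedding $\si$
of $F$ has two extensions to $\Q(\la)$, taking $\la$ to $\beta_\si$ and $-1/\beta_\si$, say.
Neither $1/\la$ nor $-\la$ is a conjugate of $\la$. Hence we may take $|\beta_\si|>1$, and the
squares $\beta_\si^2$ are distinct. It follows that $\tau_j=U_{2j+1}$ is separating, with
$$
\mu_\si=\beta_\si^2,\qquad\kappa_\si=\beta_\si^2/(1+\beta_\si^2).
$$
By Lemma \ref{L-span} there is a positive integer $D$ with $D\Z[u]\subset\sum_j\Z\tau_j$.

Take $y=(1,\ga)^{\tr}$, where $\ga\in\Z[u]$ is positive and $\si(\ga)<0$ for every real
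$\si\ne\id$. Let $\mathcal G$ be the family (\ref{E-gens}). The group $\Lambda$ that it generates
contains each $\tau_jy$, and so contains $D\Z[u]\,y$. The sequence $(U_k)$ is purely periodic
modulo $D\Z[u]$, since its recurrence can be run backwards. As $U_0=0$, there are arbitrarily
large even $M$ with $U_My\in\Lambda$. Also $\si(U_M)=o(U_M)$ for $\si\ne\id$, because
$|\beta_\si|<\la$.

Proposition \ref{P-cone} now gives symmetric matrices $Y_0,\dots,Y_J$ with positive integer
entries, and an even $M>2J+1$, such that $U_My=\sum_jU_{2j+1}Y_jy$. Multiplying by
$\la^M(\la+\la^{-1})$, we get
$$
(\la^{2M}-1)\,y=\sum_{j=0}^J(\la^{M+2j+1}+\la^{M-2j-1})\,Y_j\,y.
$$
This is (\ref{E-main}) with $N=2M$, and with $X_s=0$ for all even $s$. The graph is connected,
since $X_{M+1}$ is positive and $M+1$ is prime to $N$. Proposition \ref{P-model} gives the model.
\end{proof}

\section{\bf{Examples and remarks}}

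For small units a relation (\ref{E-main}) can often be found by hand, with $n=1$. The simplest is
$\la^3-1=\la+\la^2$, whose real root is $1.8392\cdots$. Here $\Gamma$ is a triangle, and the
corners of the three parallelograms form a single class. So the surface is $\mathcal N_4$. We
recover the stretch factor of Arnoux and Yoccoz \cite{AY}, which also appears in the family of
Liechti and Strenner \cite{LS}.

The smallest Pisot number $\la=1.3247\cdots$ is the real zero of $t^3-t-1$. It satisfies
$$
\la^6+\la^7=2+4\la+3\la^2,\qquad\la^{13}=7+12\la+9\la^2,
$$
and therefore
$$
\la^{13}-1=3\la^6+3\la^7.
$$
Let $p,q,r$ be the three half-edges leading from a vertex $a$ to $a+6$, and use the cyclic order
$p,q,r,\bar p,\bar q,\bar r$ on the quotient graph. The corners of the $39$ parallelograms fall
into $15$ classes, so this $\la$ is a stretch factor on $\mathcal N_{26}$. We have not tried to
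find the least genus for a given $\la$, and our proof gives no good bound for it.

Finally, Theorem \ref{ThN} has a bearing on the Sah--Arnoux--Fathi invariant. Strenner \cite{St2}
showed that this invariant vanishes for maps lifted from nonorientable surfaces, and gave a
criterion for a map not to be such a lift. Do and Schmidt \cite{DS} proved that, for an
orientation-preserving pseudo-Anosov map with orientable foliations, it vanishes exactly when
$1/\la$ is not a conjugate of $\la$. In that case $\la$ satisfies (b), by the fact quoted before
Lemma \ref{L-nec}. So every such map with vanishing invariant has the same stretch factor as some
lift from a nonorientable surface, and the stretch factor alone can never show that it is not a
lift.

\end{document}
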